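\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\db}{\bar\partial}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\gen}{\mathsf{g}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}

\title{The adiabatic limit of Seiberg--Witten monopoles on Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

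\begin{document}

\begin{abstract}
We study the Seiberg--Witten equations on a symplectic Lefschetz fibration whose base is stretched away from the critical values. Salamon and Cieliebak--Gaio--Salamon predicted that in such a limit monopoles become holomorphic sections of the family of symmetric products of the fibres. We prove that every sequence of monopoles has a subsequence which converges smoothly to such a section off finitely many fibres, and that the lost energy is quantized. Conversely, every rigid section is the limit of a unique family of monopoles. If the fibres are irreducible and the degree exceeds their genus, we obtain a bijection between the two moduli spaces for a generic perturbation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we describe Seiberg--Witten monopoles on a fibred four-manifold whose base is large compared with its fibres. We first recall the predicted answer and the work related to it, and then state our results.

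\subsection{Monopoles and symmetric products}

Let $\pi:X\to S$ be a fibration of a four-manifold by closed surfaces, and let $E\to X$ be a line bundle of degree $d$ on the fibres. When the base is stretched, the Seiberg--Witten equations force the restriction of a monopole to a fibre $\Sigma$ to be close to a vortex. The moduli space of vortices is $\mathrm{Sym}^d\Sigma$ (\cite{Bradlow}, \cite{GP}), so one expects the monopole to approach a section of a family of symmetric products.

Salamon \cite{Salamon} proposed this limit as the counterpart of his theorem with Dostoglou on instantons \cite{DoSa}, and derived the limiting equation formally. Cieliebak--Gaio--Salamon \cite[Section 5.7]{CGS} formulated it for fibrations over a surface, as an infinite dimensional case of their Conjecture 3.6.

\begin{conj}[\cite{Salamon}, \cite{CGS}]\label{conj}
In the adiabatic limit, monopoles on $X$ correspond to holomorphic sections of the family over $S$ whose fibres are the $d$-fold symmetric products of the fibres of $\pi$.
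\end{conj}

\subsection{Related work}

For vortices with a finite dimensional target, the adiabatic limit was established under monotonicity assumptions by Gaio--Salamon \cite{GS}, and its bubbling was studied by Ziltener \cite{Ziltener} and Wang--Xu \cite{WX}. For the Seiberg--Witten equations there are results in dimension three, among them those of Nicolaescu \cite{Nic} and Doan \cite{Doan}. Recently Wilson \cite{Wilson} constructed multi-monopoles on mapping tori from solutions of the limiting equation. In dimension four, monopoles on a K\"ahler surface are described by divisors, and Donghao Wang \cite{Wang} extended this description to $\mathbb C\times\Sigma$.

The symplectic side of Conjecture \ref{conj} was developed by Donaldson--Smith \cite{DS}, Smith \cite{Smith} and Perutz \cite{Perutz1}, \cite{Perutz2}. For fibrations of high degree, Usher \cite{Usher} identified the count of sections with the Gromov invariant. By Taubes's theorem \cite{Taubes}, which rests on a different limit, it then equals the Seiberg--Witten invariant. These results compare invariants. We know of no proof of the correspondence between solutions for non-integrable fibrations in dimension four, even for surface bundles.

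\subsection{Main results}

We consider a symplectic Lefschetz fibration $\pi:(X,\Omega)\to S$ as in Hypothesis \ref{hyp}. We use the metrics associated with
\[
\omega_t=\Omega+t^{-1}\pi^*\omega_S,\qquad t=\chi+\eps^2,
\]
where $\chi\geq0$ is positive exactly on a union $D$ of small discs around the critical values. For a surface bundle $\chi=0$, and this is the usual adiabatic family. The solutions of the Seiberg--Witten equations \eqref{SW} will be called \emph{$\eps$-monopoles}.

In Section \ref{sec2} we equip the relative Hilbert scheme $X^{[d]}\to S$ with an almost complex structure. We show that each holomorphic section $m$ gives a solution $x(m)$ of \eqref{SW} with $\eps=0$. Our first result can be summarized as follows; the full statement is Theorem \ref{thmcpt}.

\begin{thm}\label{thmA}
Every sequence of $\eps_n$-monopoles with $\eps_n\to0$ has a subsequence which converges in $C^\infty_{loc}$, modulo gauge and off finitely many fibres, to a solution with $\eps=0$. The limit is given by a holomorphic section of $X^{[d]}$ together with a divisor supported in fibres. The energy lost at each exceptional fibre is a positive integer multiple of a fixed constant, and these integers account for the change in the Chern class.
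\end{thm}

Put $\cc=c_1(E)$, and suppose that $\cc^2-K\cdot\cc=2l\geq0$, where $K$ is the canonical class. Fix points $o_1,\dots,o_l$ in distinct fibres, outside the closure of the region $\pi^{-1}(U)$ of Hypothesis \ref{hyp}. Let $\mathcal M_\eps$ be the set of gauge classes of $\eps$-monopoles $(A,\alpha,\beta)$ on $E$ with $\alpha(o_i)=0$ for all $i$. Let $\mathcal M$ be the set of holomorphic sections of class $\cc$ passing through all the $o_i$.

\begin{thm}\label{thmB}
Let $m\in\mathcal M$ be rigid (Definition \ref{rigid}). For small $\eps$ there is a transversally cut out point $x_\eps(m)\in\mathcal M_\eps$ with $x_\eps(m)-x(m)=O(\eps^2)$ in every $C^k$ norm. If $\eps_n\to0$ and $x_n\in\mathcal M_{\eps_n}$ converges to $x(m)$ in $C^\infty$ modulo gauge, then $x_n=x_{\eps_n}(m)$ for large $n$.
\end{thm}

\begin{thm}\label{thmC}
Suppose that all fibres are irreducible, and let $\gen$ be the genus of a smooth fibre. Suppose that $d>\gen$, or that $d=\gen$ and $l=0$. Then for a residual set of perturbations $\eta$ the set $\mathcal M$ is finite, all its elements are rigid, and
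\[
\mathcal M\longrightarrow\mathcal M_\eps,\qquad m\longmapsto x_\eps(m),
\]
is a bijection for all small $\eps>0$.
\end{thm}

\begin{rem}
Theorems \ref{thmA} and \ref{thmB} hold in every degree $d\geq1$. The restriction in Theorem \ref{thmC} serves only to exclude bubbling. The cutoff $\chi$ keeps the geometry bounded near the nodes. It can be as small as we like, and $\mathcal M$ does not depend on it. So by letting $\chi$ shrink slowly with $\eps$, one obtains the bijection along a sequence of metrics for which all the fibres collapse. We do not compare orientations, and we do not treat bases with cylindrical ends.
\end{rem}

The proofs rest on two observations. First, the energy density agrees with a closed $4$-form up to lower order terms. This bounds the energy, and it expresses the lost energy as a relative Chern number without any analysis of necks. Second, the field $\beta$ and the horizontal part of the connection act as Lagrange multipliers, and $t$ enters as a penalization with a favourable sign. This gives estimates for a \emph{fixed} metric which are uniform down to $t=0$. In the blow-up argument we compare the rate of concentration with the adiabatic scale, as in \cite{DoSa}, \cite{GS} and \cite[Section 3]{WX}.

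\subsection{Organization of the paper}

Section \ref{sec2} introduces the equations and identifies their solutions for $\eps=0$. Section \ref{sec3} gives the energy bound, and Section \ref{sec4} the uniform local estimate. We prove compactness in Section \ref{sec5}, and Theorems \ref{thmB} and \ref{thmC} in Section \ref{sec6}. Appendix \ref{appA} treats a degenerate scalar equation which is needed near the singular fibres.

\section{Monopoles and Holomorphic Sections}\label{sec2}

In this section we fix the setting and study the equations for $\eps=0$.

\subsection{The equations}

\begin{hyp}\label{hyp}
$(X,\Omega,J)$ is a closed connected almost K\"ahler four-manifold, and $\pi:X\to S$ is a pseudoholomorphic map onto a closed Riemann surface, with connected fibres. There is a union $U\subset S$ of coordinate discs with disjoint closures, one centred at each critical value, such that $J$ is integrable on $\pi^{-1}(U)$. Each singular fibre contains one critical point, and this point is nondegenerate.
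\end{hyp}

Write $\Sigma_s=\pi^{-1}(s)$, and write $[\Sigma]$ for the fibre class and for its Poincar\'e dual. Choose smaller concentric discs $D_0\Subset D\Subset U$, and a smooth function $\zeta\geq0$ on $S$ with $\{\zeta>0\}=D$. Put $\chi=\zeta^4$ and $t=\chi+\eps^2$, and assume $t\leq1$. Uniformly in $\eps$,
\begin{equation}\label{tbounds}
|\nabla t|\leq Ct^{3/4},\qquad |\nabla^2t|\leq Ct^{1/2},\qquad |\nabla^jt|\leq C_j\quad(j\geq3).
\end{equation}
Fix an area form $\omega_S$, and let $g_t$ be the metric determined by $\omega_t$ and $J$.

Let $E$ be a Hermitian line bundle with $d=c_1(E)\cdot[\Sigma]\geq1$. Fix a constant $\tau$ with
\[
\hbar:=2\pi\big(\tau\,[\Omega]\cdot[\Sigma]-2\pi d\big)>0,
\]
and a form $\eta\in\Omega^{0,2}(X)$ which vanishes over $U$. The unknown $x=(A,\alpha,\beta)$ consists of a unitary connection on $E$, a section $\alpha$ of $E$, and $\beta\in\Omega^{0,2}(E)$. After a constant rescaling of the spinor $(\alpha,\beta)$, the Seiberg--Witten equations for $g_t$ with Taubes's perturbation read (see \cite{HT})
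\begin{equation}\label{SW}
\db_A\alpha+\db_A^*\beta=0,\qquad F_A^{0,2}=\bar\alpha\beta+\eta,\qquad i\Lambda_tF_A+|\alpha|^2-|\beta|_t^2=\tau .
\end{equation}
Their index modulo gauge is $\cc^2-K\cdot\cc$.

\subsubsection*{The splitting}

Over the regular values write $TX=V\oplus H$, where $V=\ker d\pi$ and $H$ is its $\Omega$-orthogonal complement. Then $\Omega=\omega_V+f\omega_S$ with $f>0$. With $\rho=1+tf$ we have
\[
\omega_t=\omega_V+t^{-1}\rho\,\omega_S,\qquad \Lambda_t=\Lambda_V+\frac t\rho\Lambda_H,\qquad |\beta|_t^2=\frac t\rho|\beta|^2 .
\]
Put $S'=S\smallsetminus D_0$ and $X'=\pi^{-1}(S')$. Norms without a subscript, and the form $\vol$, refer to a fixed metric on $X$ which is given by $\omega_V+\omega_S$ on $X'$.

Write $B=iF_A=B_V\omega_V+B_H\omega_S+B_{mix}$. In a holomorphic coordinate $s=s_1+is_2$ write $\beta=d\bar s\wedge\gamma$. Since $\db_A^*\beta=-i\Lambda_t\partial_A\beta$, the system \eqref{SW} consists of the \emph{horizontal equations}
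\begin{equation}\label{hor}
F_A^{0,2}-\bar\alpha\beta=\eta,\qquad \db_H\alpha=(\db_V^*\gamma)\,d\bar s,
\end{equation}
and the \emph{vertical equations}
\begin{equation}\label{ver}
\rho\,\db_V\alpha=it\Lambda_H\partial_A\beta,\qquad \rho\,(B_V+|\alpha|^2-\tau)=-t(B_H-|\beta|^2).
\end{equation}
If $\omega_S=ds_1\wedge ds_2$, then $i\Lambda_H\partial_A\beta=2\nabla_s\gamma$ up to a term of order zero. These equations make sense where $t=0$. So does the operator $d^*$ of $g_t$, which is $\pm\Lambda_t dJ$ on $1$-forms. We call a smooth solution with $\eps=0$ an \emph{adiabatic solution}.

We shall use the following consequence of the first two equations in \eqref{SW}:
\begin{equation}\label{Xi}
\begin{split}
\Xi:=\Re d(\bar\beta\wedge d_A\alpha)={}&\big(|\db_A\alpha|_t^2+|\alpha|^2|\beta|_t^2\big)\vol_t\\
&+\Re\big(\alpha\bar\beta\wedge\eta+(d_A\bar\beta)^{1,2}\wedge\partial_A\alpha\big).
\end{split}
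\end{equation}
Indeed, the Dirac equation says that $i\partial_A\beta=\omega_t\wedge\db_A\alpha$. By \eqref{ver}, over $S'$ the first term of \eqref{Xi} equals
\[
\Big(|\db_H\alpha|^2+\frac t\rho|\Lambda_H\partial_A\beta|^2+|\alpha|^2|\beta|^2\Big)\vol,
\]
and in this form the identity also holds where $t=0$. The second line of \eqref{Xi} vanishes over $U$. Elsewhere it is $O\big(|\beta|(1+|d_V\alpha|)\big)$, because $(d_A\bar\beta)^{1,2}$ is tensorial in $\beta$ and contains the factor $ds$.

\subsection{The family of vortex moduli spaces}\label{secJ}

A \emph{vortex} on a smooth fibre $\Sigma$ is a pair $(A,\alpha)$ with $\db_A\alpha=0$ and $B_V+|\alpha|^2=\tau$. Since $\hbar>0$, every holomorphic pair with $\alpha\not\equiv0$ is complex gauge equivalent to a vortex, which is unique up to gauge. Taking the divisor of $\alpha$ identifies the moduli space of vortices biholomorphically with $\mathrm{Sym}^d\Sigma$ (\cite{Bradlow}, \cite{GP}).

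For a vortex define
\begin{gather*}
T:\Omega^0(\Sigma,\mathbb C)\oplus\Omega^{0,1}(\Sigma,E)\to\Omega^{0,1}(\Sigma)\oplus\Omega^0(\Sigma,E),\\
T(\psi,\gamma)=(-\db\psi-\bar\alpha\gamma,\ \psi\alpha-\db_A^*\gamma).
\end{gather*}
As $\db_A\alpha=0$, we have
\[
\|T(\psi,\gamma)\|^2=\|\db\psi\|^2+\|\psi\alpha\|^2+\|\db_A^*\gamma\|^2+\|\bar\alpha\gamma\|^2 .
\]
Thus the elliptic operator $T$ is injective. The tangent space of the moduli space is $\ker T^*$, and we let $\Pi$ be the orthogonal projection onto it. In particular the moduli spaces form a smooth bundle over the set of regular values.

Lift a local section $m$ of this bundle to a pair $(A,\alpha)$ on $X$ which is a vortex on each fibre. Write $(F_A^{0,2}-\eta,\db_H\alpha)=d\bar s\wedge\sigma$. Then \eqref{hor} reads $\sigma+T(0,\gamma)=0$, and adding $\psi\,d\bar s$ to $A^{0,1}$ adds $T(\psi,0)$ to $\sigma$. This has two consequences.
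\begin{enumerate}
\item $\Pi\sigma$ depends only on $m$.
\item The equations with $t=0$ can be solved for $\beta$ and the horizontal part of $A$ if and only if $\Pi\sigma=0$. The solution is then unique.
\end{enumerate}
In a local trivialization, $\Pi\sigma=\frac12(\partial_1m+I\partial_2m)+\nu(s,m)$, where $I$ is the complex structure of the moduli space and $\nu$ is smooth. So $\Pi\sigma=0$ is the Cauchy--Riemann equation of an almost complex structure $\JJ$ on the total space, which equals $I$ on the fibres and makes the projection holomorphic. This is the formal reduction of \cite{Salamon}.

Now suppose that we are over $U$ and that $t=0$. Applying $\db_A$ to the Dirac equation gives
\begin{equation}\label{fibvanish}
(\db_V\db_V^*+|\alpha|^2)\gamma=0
\end{equation}
on each fibre, so $\beta=0$. Hence the divisors of a $\JJ$-holomorphic section form a holomorphic curve. Conversely, such a curve defines a holomorphic pair, and with the fibrewise vortex metric this pair has $\sigma=0$.

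It follows that over the regular values in $U$ the structure $\JJ$ is that of the relative Hilbert scheme of $d$ points. The latter is a complex manifold over all of $U$ (\cite{DS}, \cite{Smith}). Gluing, we obtain an almost complex manifold $(X^{[d]},\JJ)$ over $S$. By the universal property of the Hilbert scheme, its holomorphic sections over $U$ are the effective divisors $C_m\subset\pi^{-1}(U)$ of degree $d$ on the fibres which have no component in a fibre.

\subsection{Adiabatic solutions}

\begin{lemma}\label{lemvanish}
Let $Z\subset S\smallsetminus D$ be finite, and let $x$ be an adiabatic solution over $U\smallsetminus Z$. Suppose that near $Z$ we have $\beta\in L^2$ and $d_V\alpha$ is bounded. Then $\beta=0$ and $(A,\alpha)$ is a holomorphic pair.
\end{lemma}

\begin{proof}
By \eqref{fibvanish}, $\beta=0$ outside $\pi^{-1}(D)$. Integrate \eqref{Xi} over discs slightly larger than $D$, with small discs around $Z$ removed. The boundary term along a small circle is at most a constant times the integral of $\|\beta\|_{L^2(\Sigma_s)}$ over that circle. This tends to zero along a sequence of radii. Hence $\db_A\alpha=0$ and $\bar\alpha\beta=0$, and so $F_A^{0,2}=0$. The holomorphic section $\alpha$ is nonzero on a dense set, so $\beta=0$.
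\end{proof}

\begin{prop}\label{propadiabatic}
Isomorphism classes of adiabatic solutions, on line bundles of degree $d$ on the fibres, are in bijection with pairs $(m,W)$. Here $m$ is a holomorphic section of $X^{[d]}$, and $W$ is an effective divisor supported in fibres over $D$.
\end{prop}

\begin{proof}
An adiabatic solution defines a holomorphic section over $S\smallsetminus\overline D$. By Lemma \ref{lemvanish} it also defines a divisor $C_m+W$ over $U$. Here $W$ lies over $D$, because $\alpha$ is a vortex on the other fibres.

Suppose that two solutions give the same pair. Then they are uniquely isomorphic over $S\smallsetminus D$. Over $U$ they are the same holomorphic pair, with Hermitian metrics differing by a factor $e^{2h}$, and $h=0$ outside $\pi^{-1}(D)$. The last equation in \eqref{SW} gives $\Delta h+|\alpha|^2(e^{2h}-1)=0$, where $\Delta=d^*d$. So $h=0$ by Lemma \ref{lemmax}.

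Conversely, let $(m,W)$ be given. Vortices have no automorphisms, so the local lifts of $m$ glue to a solution of the equations with $t=0$ over the regular values. Over $U$ this is the pair $\mathcal O(C_m)$ with its canonical section and a Hermitian metric. Replace it by $\mathcal O(C_m+W)$, with a smooth metric which agrees with the old one outside a compact subset of $\pi^{-1}(D)$. The first two equations in \eqref{SW} now hold with $t=\chi$, and the third holds up to an error in $\chi C^\infty$. Lemma \ref{lemKW} removes this error by a conformal change of the metric over $D$.
\end{proof}

We write $x(m,W)$ for the corresponding solution, and $x(m)=x(m,0)$. The \emph{class} $\cc(m)$ of $m$ is the first Chern class of the bundle carrying $x(m)$. The bundle carrying $x(m,W)$ has first Chern class $\cc(m)+[W]$.

Let $D_m$ be the linearized Cauchy--Riemann operator at $m$. Its real index is given by (\cite{Smith}, \cite{Perutz2})
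\begin{equation}\label{index}
\operatorname{ind}D_m=\cc(m)^2-K\cdot\cc(m).
\end{equation}

\begin{defn}\label{rigid}
The divisors containing $o_i$ form a smooth hypersurface $Y_i$ in $\mathrm{Sym}^d\Sigma_{\pi(o_i)}$. A section $m$ \emph{passes through} $o_i$ if $m(\pi(o_i))\in Y_i$. A section $m\in\mathcal M$ is \emph{rigid} if $\ker D_m$ contains no nonzero element which is tangent to all the $Y_i$.
\end{defn}

\section{The Energy Bound}\label{sec3}

In this section $x$ is an $\eps$-monopole on $E$ with $\eps>0$, and all constants are independent of $x$ and $\eps$.

Near the fibre over $s_0$ use the coordinate $(s-s_0)/\sqrt{t(s_0)}$. By \eqref{tbounds}, the metrics $g_t$ have uniformly bounded geometry, $J$ and $\eta$ have bounded covariant derivatives, and $t$ varies by a bounded factor on unit balls. For $\Phi=(\alpha,\beta)$ the Weitzenb\"ock formula therefore gives
\[
\Delta|\Phi|_t^2+2|\nabla\Phi|_t^2\leq C-c|\Phi|_t^4 .
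\]
So $|\Phi|_t$ is bounded, and $\nabla\Phi$ is bounded in $L^2$ on each unit ball.

Put $G=1+|\nabla\Phi|_t$. We differentiate $\beta$ using $A$ and a fixed unitary connection on $\Lambda^{0,2}$. Then
\begin{equation}\label{crude}
|\alpha|+\sqrt t\,|\beta|\leq C,\qquad |d_V\alpha|+\sqrt t\,|\nabla_V\beta|+t|\nabla_H\beta|\leq CG,\qquad \int_XG^2\,\vol\leq C .
\end{equation}

\begin{defn}
The \emph{energy density} on $X'$ and the \emph{fibre energy} on $S'$ are
\[
e=|d_H\alpha|^2+t|\nabla_H\beta|^2+\tfrac12|B_{mix}|^2+\frac t\rho B_H^2,\qquad \en(s)=\int_{\Sigma_s}e\,\omega_V .
\]
\end{defn}

\begin{lemma}\label{lemfibre}
There is $c_0>0$ such that $t\en(s)\leq c_0$ implies $\|\alpha\|^2_{L^2(\Sigma_s)}\geq c_0$. Moreover, for all $s\in S'$,
\[
\|\beta\|^2_{L^2(\Sigma_s)}\leq C(1+\en(s)).
\]
\end{lemma}

\begin{proof}
Integrating the second equation in \eqref{ver} over the fibre gives $\|\alpha\|^2\geq\hbar/2\pi-C\sqrt{t\en}$. This proves the first assertion. If $t\en\geq c_0$, the second follows from $t|\beta|^2\leq C$.

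If $t\en\leq c_0$, then $\|B_V\|_{L^2}\leq C$, $|\alpha|\leq C$ and $\|\alpha\|^2\geq c_0$. We claim that these bounds imply
\begin{equation}\label{poincare}
\|\gamma\|\leq C\big(\|\db_V^*\gamma\|+\|\bar\alpha\gamma\|\big).
\end{equation}
Otherwise take a sequence of counterexamples with $\|\gamma_n\|=1$. After changing gauge and passing to a subsequence, the connections and the $\gamma_n$ converge weakly in $H^1$, and $|\alpha_n|^2$ converges weakly-$*$ in $L^\infty$ to some $b\geq0$ with $b\not\equiv0$. The limit $\gamma$ is nonzero and satisfies $\db_V^*\gamma=0$, so it is nonzero almost everywhere. This contradicts $\int b|\gamma|^2=0$.

Finally, by \eqref{hor} the right side of \eqref{poincare} is at most $C(1+\sqrt\en)$.
\end{proof}

Put $\lambda_\alpha=\Im(\bar\alpha\,d_A\alpha)$, define $\lambda_\beta$ in the same way, and consider the closed $4$-form
\begin{equation}\label{Theta}
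\Theta=\big(\tau B+d\lambda_\alpha-d(t\lambda_\beta)\big)\wedge\Omega-\tfrac12B\wedge B+2\Xi .
\end{equation}

\begin{prop}\label{propenergy}
On $X'$ we have
\begin{equation}\label{ThetaE}
\big|\Theta/\vol-e\big|\leq C\big(G^2+G|\beta|+\sqrt e+t^{1/4}|\beta|\sqrt e\big).
\end{equation}
Moreover,
\[
\int_{X'}(e+|\beta|^2)\,\vol+\int_{X\smallsetminus X'}|B|^2\,\vol\leq C .
\]
\end{prop}

\begin{proof}
Write $\equiv$ for equality modulo the right side of \eqref{ThetaE}, and omit $\vol$. We have $d\lambda_\alpha=\Im(\overline{d_A\alpha}\wedge d_A\alpha)-|\alpha|^2B$, and there is a similar formula for $d\lambda_\beta$. Also $|B_V|\leq C(1+\sqrt e)$ by \eqref{ver}. So by \eqref{crude} the part $f\omega_S$ of $\Omega$ contributes only errors. Using \eqref{tbounds} for the term containing $dt$, we find
\begin{align*}
(\tau B+d\lambda_\alpha)\wedge\Omega&\equiv|d_H\alpha|^2-2|\db_H\alpha|^2+(\tau-|\alpha|^2)B_H,\\
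-d(t\lambda_\beta)\wedge\Omega&\equiv t|\nabla_H\beta|^2-2t|\partial_H\beta|^2+t|\beta|^2B_H,\\
-\tfrac12B\wedge B&=-B_VB_H+\tfrac12|B_{mix}|^2-2|F_A^{0,2}|^2,\\
2\Xi&\equiv2|\db_H\alpha|^2+2t|\partial_H\beta|^2+2|\alpha|^2|\beta|^2 .
\end{align*}
By \eqref{hor}, $|F_A^{0,2}|^2\equiv|\alpha|^2|\beta|^2$. By \eqref{ver},
\[
(\tau-|\alpha|^2-B_V)B_H=\frac t\rho B_H(B_H-|\beta|^2)\equiv\frac t\rho B_H^2-t|\beta|^2B_H .
\]
Adding the four lines gives \eqref{ThetaE}.

Let $\mathcal E=\int_{X'}e\,\vol$. By Lemma \ref{lemfibre}, $\int_{X'}|\beta|^2\leq C(1+\mathcal E)$. For any $t_1>0$ we have $|\beta|\leq C(t_1)$ on $\{t\geq t_1\}$. Hence the right side of \eqref{ThetaE} has integral at most
\[
Ct_1^{1/4}\mathcal E+C(t_1)(1+\sqrt{\mathcal E}).
\]
Over $D_0$ the function $t$ is bounded below and the self-dual part of $B$ is bounded, so $\Theta/\vol\geq c|B|^2-CG^2$ there. Finally
\[
\int_X\Theta=2\pi\tau\,\cc\cdot[\Omega]-2\pi^2\cc^2
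\]
is a topological constant. Choosing $t_1$ small proves the bound.
\end{proof}

\begin{cor}\label{corunit}
All covariant derivatives of $F_A$, $\alpha$ and $\beta$, including those of order zero, are uniformly bounded with respect to $g_t$.
\end{cor}

\begin{proof}
On $X'$ we have $|F_A|_t^2\vol_t\leq C(t^{-1}+e)\vol$. So Proposition \ref{propenergy} bounds $F_A$ in $L^2$ on every unit ball. Since $|\Phi|_t$ is bounded, the usual elliptic bootstrapping in a local Coulomb gauge applies.
\end{proof}

\section{The Local Estimate}\label{sec4}

In this section we prove the estimate on which both compactness and the implicit function theorem depend.

\subsection{The equations near a constant vortex}

Fix $s_0\in S\smallsetminus D$, put $\Sigma=\Sigma_{s_0}$, and trivialize $X$ and $E$ in the base directions near $s_0$. Let $\DD_r$ be the disc of radius $r$, and $\DD=\DD_1$.

To \emph{zoom} with radius $r$ at a point $s'$ near $s_0$ means to pull back to $\DD\times\Sigma$ by $s\mapsto s'+rs$. If $\omega_S=\kappa\,ds_1\wedge ds_2$, we replace $\omega_S$ by $ds_1\wedge ds_2$ and $t$ by $t/(\kappa r^2)$. This leaves $g_t$ and the equations unchanged, and it multiplies $\sqrt e$ and $|\beta|$ by $r\sqrt\kappa$, up to lower order terms. The bounds \eqref{tbounds} persist with uniform constants. As $r\to0$ and $s'\to s_0$, the data $\Omega,J,\eta$ converge in $C^\infty$ to the pullback of $\Omega|_\Sigma$, the product complex structure, and $0$.

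Fix a vortex $(A^\flat,\alpha^\flat)$ on $\Sigma$, with operator $T$. Write
\[
A=A^\flat-i(a+\phi_1ds_1+\phi_2ds_2),\qquad\alpha=\alpha^\flat+\alpha',
\]
where $a$ is a family of $1$-forms on $\Sigma$. Identify the vertical $(0,1)$-forms with those of $\Sigma$ by projection, and put
\[
y=(q,p),\qquad q=\big((-ia)^{0,1},\alpha'\big),\qquad p=(\psi,\gamma),\qquad\psi=-\tfrac i2(\phi_1+i\phi_2).
\]
For product data, the linearization of \eqref{hor} at $y=0$ is $\partial_{\bar s}q+Tp$. We have $4\partial_s\psi=\operatorname{curl}\phi-i\operatorname{div}\phi$. So the linearizations of the two equations in \eqref{ver} are
\[
-(T^*q+2t\partial_sp)_2\qquad\text{and}\qquad2\Re(T^*q+2t\partial_sp)_1,
\]
where the subscripts denote components.

The remaining real component is a gauge condition. We use one of the following.
\begin{enumerate}
\item The \emph{fibrewise gauge} is $2\Im(T^*q)_1=d_\Sigma^*a+2\Im(\bar\alpha^\flat\alpha')=0$. In this case put $P(\psi,\gamma)=(\Re\psi,\gamma)$.
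\item The \emph{Coulomb gauge} uses the operator $d^*$ of $g_t$ in place of $d^*_\Sigma$. For product data it reads $2\Im(T^*q+2t\partial_sp)_1=0$. In this case put $P=\mathrm{id}$.
\end{enumerate}

For general data we multiply the Coulomb condition by $\rho$, as in \eqref{ver}. In either gauge, the equations and their linearizations then have the form
\begin{equation}\label{local}
\begin{split}
\partial_{\bar s}q+Tp+R_1y+Q_1(y)&=w_1,\\
T^*q+2tP\partial_sp+R_2q+Q_2(q)+t\big(R_3y+Q_3(y)\big)&=w'+tw'' .
\end{split}
\end{equation}
The terms have the following structure.
\begin{itemize}
\item $R_1$ and $R_3$ are real linear first order operators which do not differentiate $p$ in the base directions.
\item $R_2$ is a real linear first order operator along $\Sigma$.
\item The $Q_i$ are quadratic and contain no derivatives.
\item $R_3y$, $Q_3(y)$ and $w''$ are fixed by $P$.
\end{itemize}
To check this, note that the horizontal lift of $\partial_i$ is $\partial_i$ plus a vertical field. Hence base derivatives of $p$ occur only in $B_H$, in $\Lambda_H\partial_A\beta$ and in the Coulomb condition, with the same coefficients as for product data. Also, $p$ enters \eqref{ver} only with a factor $t$.

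The coefficients of $R_1$ and $R_2$ vanish for product data when we expand at the constant vortex. They therefore tend to zero in $C^\infty$ as $r\to0$ and $s'\to s_0$. All other coefficients stay bounded.

\subsection{The estimate}

\begin{prop}\label{proplocal}
Let $k\geq2$. There are $\delta,C>0$, depending on $k$, the vortex, the constants in \eqref{tbounds} and a $C^{k+1}$ bound for the coefficients of \eqref{local}, with the following property. Suppose that $0\leq t\leq\delta$, and that the coefficients of $R_1$ and $R_2$ have $C^{k+1}$ norm at most $\delta$. Let $y$ be a smooth solution of \eqref{local} on $\overline\DD\times\Sigma$. Suppose that either all $Q_i$ vanish or $\|y\|_{L^\infty}\leq\delta$. Then
\[
\|q\|_{H^{k+1}(\DD_{1/2}\times\Sigma)}+\|p\|_{H^k(\DD_{1/2}\times\Sigma)}\leq C\big(\mathcal W+\|y\|_{L^2}+\|t^k\nabla^kp\|_{L^2}\big),
\]
where $\mathcal W=\|w_1\|_{H^k}+\|w'\|_{H^{k+1}}+\|w''\|_{H^k}$.
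\end{prop}

\begin{proof}
\textbf{Step 1.} We first treat the model operator. Let $y$ have compact support, and suppose that
\[
\partial_{\bar s}q+Tp=u_0,\qquad T^*q+2tP\partial_sp=u_1+\sqrt t\,u_2,\qquad Pu_2=u_2 .
\]
We use real $L^2$ inner products. Integration by parts gives $\langle\partial_{\bar s}q,Tp\rangle=-\langle T^*q,\partial_sp\rangle$. Therefore
\[
\|u_0\|^2=\|\partial_{\bar s}q\|^2+\|Tp\|^2+4\|\sqrt t\,P\partial_sp\|^2+2\langle\partial_{\bar s}u_1,p\rangle-2\langle u_2,\sqrt t\,P\partial_sp\rangle .
\]
As $T$ is elliptic and injective, $\|Tp\|$ controls $\|p\|+\|\nabla_\Sigma p\|$. Also $\|T^*q\|+\|q\|$ controls $\|\nabla_\Sigma q\|$. Put
\[
\|u\|_*=\|u\|+\sum_{i=1}^2\|\partial_iu\|_{L^2(\DD;H^{-1}(\Sigma))}.
\]
Young's inequality now gives
\begin{equation}\label{model}
\|q\|_{H^1}+\|p\|+\|\nabla_\Sigma p\|\leq C\big(\|u_0\|+\|u_1\|_*+\|u_2\|+\|q\|\big).
\end{equation}

\textbf{Step 2.} Define
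\[
|y|_{k,r}=\|q\|_{H^{k+1}}+\|p\|_{H^k}+\|\nabla_\Sigma p\|_{H^k},
\]
with norms taken over $\DD_r\times\Sigma$. For $\frac12\leq r<R\leq1$, choose a cutoff $\varrho(s)$ supported in $\DD_R$, equal to $1$ on $\DD_r$, with $|\nabla\varrho|\leq C/(R-r)$. Apply \eqref{model} to $\varrho\,\mathcal Dy$, where $\mathcal D$ is a product of at most $k$ derivatives along $\partial_1$, $\partial_2$ and fixed vector fields on $\Sigma$.

Call a contribution \emph{lower order} if it is at most $C(R-r)^{-1}(|y|_{k-1,R}+\mathcal W)$. The terms $w_1$ and $w'$ are lower order. There are four other contributions.

(a) The commutators of $\varrho\mathcal D$ with $\partial_{\bar s}$ and $T$ go into $u_0$, and the commutator with $T^*$ goes into $u_1$. They are lower order. For the last one we use the fact that $\nabla_\Sigma:L^2(\Sigma)\to H^{-1}(\Sigma)$ is bounded.

(b) The term $R_1y+Q_1(y)$ goes into $u_0$, and $R_2q+Q_2(q)$ goes into $u_1$. By the same fact and Moser's inequality
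\[
\|uv\|_{H^j}\leq C\big(\|u\|_{L^\infty}\|v\|_{H^j}+\|v\|_{L^\infty}\|u\|_{H^j}\big),
\]
they contribute at most $C\delta|y|_{k,R}$ plus lower order terms.

(c) Put $z=w''-R_3y-Q_3(y)$, so that $\|z\|_{H^j}\leq\mathcal W+C|y|_{j,R}$ for $j\leq k$. In $\varrho\mathcal D(tz)$, the terms with at most one derivative on $t$ go into $\sqrt t\,u_2$, and the others go into $u_1$. They contribute at most $C\sqrt\delta\,|y|_{k,R}$ plus lower order terms.

(d) It remains to consider the commutator of $\varrho\mathcal D$ with $2tP\partial_s$. The terms with three or more derivatives on $t$ go into $u_1$ and are lower order. All the others are fixed by $P$ and go into $\sqrt t\,u_2$. By \eqref{tbounds}, the term containing $\nabla^2t$ is lower order, and the term containing $\nabla t$ contributes at most $C\delta^{1/4}|y|_{k,R}$. For the term containing $\nabla\varrho$ we use
\[
\frac{\sqrt t}{R-r}\leq\delta+C(\delta)\frac{t^k}{(R-r)^{2k}} .
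\]

\textbf{Step 3.} By interpolation, there is $M$ such that $|y|_{k-1,R}\leq\vartheta|y|_{k,R}+C\vartheta^{-M}\|y\|_{L^2}$ for all $\vartheta\in(0,1)$. So if $\delta$ is small we obtain, for some $M'$,
\[
|y|_{k,r}\leq\tfrac12|y|_{k,R}+C(R-r)^{-M'}\big(\mathcal W+\|y\|_{L^2}+\|t^k\nabla^kp\|_{L^2}\big).
\]
Iterating over radii which increase geometrically to $1$ removes the first term on the right (see \cite[Lemma V.3.1]{Giaquinta}).
\end{proof}

\section{Compactness}\label{sec5}

In this section we prove the following precise form of Theorem \ref{thmA}.

\begin{thm}\label{thmcpt}
Let $x_n$ be $\eps_n$-monopoles on $E$ with $\eps_n\to0$. There are a subsequence, an adiabatic solution $x(m,W)$, a finite set $Z\subset S\smallsetminus D$ and positive integers $(n_z)_{z\in Z}$ with the following properties.
\begin{enumerate}
\item $x_n$ converges to $x(m,W)$ in $C^\infty$, modulo gauge, on compact subsets of $X\smallsetminus\pi^{-1}(Z)$.
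\item $\en_n\omega_S$ converges weakly to $\en\,\omega_S+\hbar\sum_zn_z\delta_z$ as measures on $S'$, where $\en$ is the fibre energy of the limit.
\item $c_1(E)=\cc(m)+[W]+\sum_zn_z[\Sigma]$.
\end{enumerate}
\end{thm}

Write $t_n=\chi+\eps_n^2$, and put
\[
N_n(s)=\max_{\Sigma_s}\big(\sqrt{e_n}+|\beta_n|\big).
\]
By Corollary \ref{corunit} we have $\sqrt{t_n}\,N_n\leq C$.

\subsection{Convergence in the absence of concentration}

\begin{lemma}\label{lemsmooth}
Suppose that $s_n\to s_0\in S\smallsetminus D$, that $r_n\leq1$ and $t_n(s_n)/r_n^2\to0$, and that $r_nN_n$ is bounded on $B_{r_n}(s_n)$. Then for each $k$ there are $\theta>0$ and a subsequence such that, after zooming with radius $\theta r_n$ at $s_n$ and changing gauge, $x_n$ is bounded in $H^k(\DD_{1/2}\times\Sigma)$.
\end{lemma}

\begin{proof}
Since $\sqrt{t_n}N_n\to0$ at $s_n$, the right sides of \eqref{ver} tend to zero on $\Sigma_{s_n}$. By Corollary \ref{corunit}, along a subsequence the restrictions of $x_n$ to these fibres converge modulo gauge to a vortex $(A^\flat,\alpha^\flat)$.

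Now zoom, and drop the index $n$. We have $t(0)\to0$ and $|\nabla t^{1/4}|\leq C\sqrt\theta$. So $t\leq C\theta^2+o(1)$ on $\DD$. The quantities $\gamma$, $\nabla_i\alpha$ and $b_i=B(\partial_i,\cdot)|_\Sigma$ are $O(\theta)$ in $L^\infty$.

In the radial gauge this gives $\|q\|_{L^\infty}\leq C\theta+o(1)$. By the implicit function theorem on each fibre, a gauge transformation which is small in $W^{1,4}(\Sigma)$ and smooth in $s$ puts $x$ into the fibrewise gauge. The new $q$ is small in $L^4(\Sigma)$. By ellipticity and Corollary \ref{corunit} it is bounded in every $C^j(\Sigma)$. Hence it is small in $L^\infty$.

We have
\begin{equation}\label{derivs}
\partial_ia=b_i+d_\Sigma\phi_i,\qquad\partial_i\alpha=\nabla_i\alpha+i\phi_i\alpha .
\end{equation}
Differentiating the gauge condition therefore gives
\begin{equation}\label{phieq}
\big(d_\Sigma^*d_\Sigma+2\Re(\bar\alpha^\flat\alpha)\big)\phi_i=-d_\Sigma^*b_i-2\Im(\bar\alpha^\flat\nabla_i\alpha).
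\end{equation}
The operator on the left is close to the invertible operator $d_\Sigma^*d_\Sigma+2|\alpha^\flat|^2$. So $\phi_i=O(\theta)$ in $W^{1,4}(\Sigma)$, and hence in $L^\infty$.

Next apply $\sqrt t\,\partial_j$ and $\nabla_\Sigma$ repeatedly to \eqref{derivs} and \eqref{phieq}. By induction and Corollary \ref{corunit}, all such derivatives of $q$ and of $\sqrt t\,p$ are bounded. Thus $|\nabla^kp|\leq Ct^{-(k+1)/2}$, and $t^k\nabla^kp$ is bounded.

Finally, $y$ solves \eqref{local}, where the right side is minus the value of the equations at the constant vortex. This is bounded in $C^\infty$. For small $\theta$ and large $n$, Proposition \ref{proplocal} gives the result.
\end{proof}

\subsection{The concentration set}

By Proposition \ref{propenergy} we may assume that $\en_n\omega_S$ converges weakly to a finite measure $\mu$. Let $Z\subset S'$ be the set of points near which the functions $N_n$ are not uniformly bounded. Since $\sqrt{t_n}N_n\leq C$, we have $Z\subset S\smallsetminus D$.

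\begin{lemma}\label{lemfinite}
The masses $\mu(\{z\})$, $z\in Z$, have a positive lower bound. In particular $Z$ is finite.
\end{lemma}

\begin{proof}
Otherwise a diagonal choice gives a subsequence, points $s_n$ and radii $r_n\to0$ such that $r_nN_n(s_n)\to\infty$ and the energy over $B_{r_n}(s_n)$ tends to zero. By Lemma \ref{lemfibre},
\begin{equation}\label{small}
\int_{\pi^{-1}(B_{r_n}(s_n))}(e_n+|\beta_n|^2)\,\vol\to0 .
\end{equation}
By Hofer's lemma \cite[Lemma 4.6.4]{MS} we may assume that $N_n\leq2\lambda_n$ on $B_{r_n}(s_n)$, where $\lambda_n=N_n(s_n)$. After passing to a subsequence there are two cases.

\textbf{I.} $\lambda_n\sqrt{t_n(s_n)}$ is bounded below by a positive constant. By Corollary \ref{corunit}, the function $t_n(e_n+|\beta_n|^2)$ has bounded gradient with respect to $g_{t_n}$. So it is bounded below on a $g_{t_n}$-ball of fixed radius centred on $\Sigma_{s_n}$. This ball lies over $B_{r_n}(s_n)$, because $\sqrt{t_n(s_n)}\leq C/\lambda_n$. This contradicts \eqref{small}.

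\textbf{II.} $\lambda_n\sqrt{t_n(s_n)}\to0$. Apply Lemma \ref{lemsmooth} with radius $1/\lambda_n$ and $k=5$. After zooming, the function $e_n+|\beta_n|^2$ is bounded in $C^1$, and it is at least $c\theta^2$ at some point of the central fibre. Its integral is therefore bounded below, which again contradicts \eqref{small}.
\end{proof}

\subsection{Proof of Theorem \ref{thmcpt}}

\textbf{Step 1: the limit.} Over $D$ apply Corollary \ref{corunit}. At a point $s_0\notin D\cup Z$ apply Lemma \ref{lemsmooth}, with $s_n=s_0$ and $r_n$ constant. It follows that all covariant derivatives of the curvature and of the spinor are bounded, for the fixed metric, on compact subsets of $X\smallsetminus\pi^{-1}(Z)$. Patching local Coulomb gauges as in \cite[Section 4.4.2]{DK}, we find a subsequence which converges there to an adiabatic solution $x$. The bounds of Section \ref{sec3} pass to the limit. By Lemma \ref{lemvanish}, $x$ is a holomorphic pair over $U\smallsetminus Z$.

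\textbf{Step 2: removal of singularities.} Let $z\in Z$. We claim that $\chi(s)\en(s)\to0$ as $s\to z$. Indeed, where $\chi>0$ the function $\chi e$ has bounded gradient with respect to $g_\chi$. The unit neighbourhood of $\Sigma_s$ lies over a disc around $s$ of radius $C\sqrt{\chi(s)}\leq C|s-z|^2$, and the energy over this disc tends to zero. This proves the claim.

By Lemma \ref{lemfibre} and Corollary \ref{corunit}, the restrictions of $x$ to the fibres near $z$ therefore lie, modulo gauge, in a $C^\infty$-compact set of holomorphic pairs with $\alpha\not\equiv0$. So $x$ defines a holomorphic section $m$ over $S\smallsetminus Z$, together with a divisor $W$ in finitely many fibres over $D$.

The vortex associated with a holomorphic pair depends smoothly on the pair and on $s$. The differential of this map is a projection along the complex gauge orbit, and it is bounded in $L^2$ uniformly on our compact set. Hence $|dm|^2\leq C(1+\en)$ near $z$, and $m$ has finite energy. Over a small disc around $z$, the structure $\JJ$ is tamed by the sum of a K\"ahler form on the fibre and a large multiple of $\omega_S$. Thus $m$ extends over $z$ by the removable singularity theorem \cite[Theorem 4.1.2]{MS}.

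Now compare $x$ with $x(m,W)$, as in the proof of Proposition \ref{propadiabatic}. The conformal factor $h$ between the two metrics vanishes over $U\smallsetminus(D\cup Z)$. It is bounded near $Z$, because both families of fibrewise pairs lie in compact sets. So $h=0$ by Lemma \ref{lemmax}, and $x$ is the restriction of $x(m,W)$. This proves (1).

\textbf{Step 3: quantization.} Let $O$ be a small disc of radius $r$ centred at $z\in Z$. Near $\pi^{-1}(\partial O)$ we have identified the two bundles so that $x_n\to x$. Let $A$ be the connection of $x(m,W)$. Change $A_n$ by $o(1)$ so that it equals $A$ near this boundary, and let $B_n'$ be the resulting curvature. Then $B_n'-B$ is a closed form with compact support in $O\times\Sigma$. Its class is $2\pi j_n[\Sigma]$, where the integer $j_n$ is the relative Chern number.

By Stokes's theorem, the integrals of the exact terms in \eqref{Theta} converge. Hence
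\begin{align*}
\int_{\pi^{-1}(O)}\big(\Theta(x_n)-\Theta(x)\big)&=\int_{\pi^{-1}(O)}(B_n'-B)\wedge\Big(\tau\Omega-\frac{B_n'+B}2\Big)+o(1)\\
&=\hbar j_n+o(1).
\end{align*}
By Corollary \ref{corunit} the function $G$ is bounded. So by Proposition \ref{propenergy},
\[
\int_{\pi^{-1}(O)}\big|\Theta(x_n)-e_n\vol\big|\leq C\big(r+\sup\nolimits_Ot_n^{1/4}\big)\leq C\big(r+\sqrt{\eps_n}\big).
\]
Since $x(m,W)$ is smooth, we get $|\mu(\{z\})-\hbar j_n|\leq Cr$ for large $n$. As $r$ is arbitrary, $\mu(\{z\})=\hbar n_z$ for an integer $n_z$, and $j_n=n_z$ for small $r$ and large $n$. By Lemma \ref{lemfinite}, $n_z>0$. This proves (2) and (3).\qed

\section{The Correspondence}\label{sec6}

In this section we prove Theorems \ref{thmB} and \ref{thmC}. Let $m\in\mathcal M$ be rigid, and put $x_0=x(m)=(A_0,\alpha_0,\beta_0)$. Write $x=x_0+y$ with $y=(-ia,\dot\alpha,\dot\beta)$. To the equations \eqref{SW} we add the conditions
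\begin{equation}\label{extra}
d^*a+2\Im(\bar\alpha_0\dot\alpha)=0,\qquad\dot\alpha(o_i)=0\quad(1\leq i\leq l),
\end{equation}
where $d^*$ refers to $g_t$. The resulting system is
\begin{equation}\label{system}
\mathcal F_\eps+L_\eps y+Q_\eps(y)=0,
\end{equation}
with $L_\eps$ linear and $Q_\eps$ quadratic. Its coefficients depend smoothly on $\eps^2$, and $\mathcal F_\eps=O(\eps^2)$ in $C^\infty$. For $\eps>0$ the operator $L_\eps$ is Fredholm of index $\cc^2-K\cdot\cc-2l=0$.

For a real function $u$, let $y_u=(-i\,du,iu\alpha_0,iu\beta_0)$ be the infinitesimal gauge transformation. The gauge component of $L_\eps y_u$ is
\[
\mathcal P_\eps u=\Delta u+2|\alpha_0|^2u .
\]

\subsection{The linearized operator}

\begin{lemma}\label{lemkernel}
$L_0$ has no nonzero smooth kernel.
\end{lemma}

\begin{proof}
Let $L_0y=0$. Over $S\smallsetminus\overline D$, the vertical equations say that $y$ defines a vertical vector field $v$ along $m$. Applying $\Pi$ to the horizontal equations gives $D_mv=0$.

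Over $U$ we have $\beta_0=0$. The form $\vartheta=\db_{A_0}\dot\alpha-ia^{0,1}\alpha_0$ satisfies
\[
\vartheta=-\db_{A_0}^*\dot\beta,\qquad\db_{A_0}\vartheta=|\alpha_0|^2\dot\beta .
\]
As in Lemma \ref{lemvanish}, we first get $\dot\beta=0$ outside $\pi^{-1}(D)$. Integrating $d(\overline{\dot\beta}\wedge\vartheta)$ then gives $\dot\beta=0$ and $\vartheta=0$ over $U$. So there $y$ is a first order deformation of the holomorphic pair. It defines a holomorphic section of $\mathcal O(C_m)|_{C_m}$, that is, a holomorphic vertical vector field along $m$.

This field extends $v$ to an element of $\ker D_m$, which is tangent to each $Y_i$. By rigidity $v=0$.

Over $S\smallsetminus\overline D$, the restriction of $y$ to each fibre is therefore an infinitesimal gauge transformation. Since $T$ is injective, $y=y_u$ there. Over $U$, the vanishing of $v$ means that $\dot\alpha=\xi\alpha_0$ and $-ia^{0,1}=-\db\xi$ for a smooth complex function $\xi$. On the overlap $\xi=iu$.

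The linearization of the last equation in \eqref{SW} gives $\mathcal P_0(\Re\xi)=0$. So $\Re\xi=0$ by Lemma \ref{lemmax}, and $y=y_u$ on all of $X$. Now \eqref{extra} gives $\mathcal P_0u=0$. Over $S\smallsetminus D$ this operator is invertible on each fibre, so $u=0$ there. Lemma \ref{lemmax} then gives $u=0$ everywhere.
\end{proof}

Let $q$ consist of $\dot\alpha$ and the restriction of $a$ to the fibres. For $w$ in the target of $L_\eps$, let $w_2$ consist of the components belonging to the vertical equations and to the gauge condition. Define
\begin{align*}
\|y\|_{(k)}&=\|y\|_{H^k(X)}+\|q\|_{H^{k+1}(X')},\\
[w]_k&=\|w\|_{H^k(X)}+\inf_{w_2=w'+tw''}\big(\|w'\|_{H^{k+1}(X')}+\|w''\|_{H^k(X')}\big).
\end{align*}
Here $\|w\|_{H^k(X)}$ includes the norm of the component in $\mathbb C^l$.

\begin{prop}\label{propinverse}
For every sufficiently large $k$ there is $C$ such that, for all small $\eps>0$, the operator $L_\eps$ is invertible and
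\[
\|y\|_{(k)}\leq C[L_\eps y]_k .
\]
\end{prop}

\begin{proof}
Fix $k\geq3$. Zoom with a small radius $r$ at a point of $S\smallsetminus D$. Then $x_0$ is close in $C^\infty$ to a constant vortex, and $t\leq C(r^2+\eps^2/r^2)$. So for small $\eps$, Proposition \ref{proplocal} applies to $L_\eps$ with all $Q_i=0$. Finitely many of the resulting half-size discs cover $S\smallsetminus D$.

On a set $\{\chi\geq\vartheta\}$ with $\vartheta>0$, the operator $L_\eps$ is uniformly elliptic. So there $\|y\|_{H^{k+1}}$ is at most $C(\vartheta)(\|L_\eps y\|_{H^k(X)}+\|y\|_{L^2(X)})$. This estimate covers the rest of $X$. It also controls the terms $\|t^k\nabla^kp\|$ of Proposition \ref{proplocal}, up to an error $C\vartheta\|y\|_{(k)}$ which we absorb. Hence, for small $\eps$,
\begin{equation}\label{apriori}
\|y\|_{(k)}\leq C_k\big([L_\eps y]_k+\|y\|_{L^2}\big).
\end{equation}

We claim that $\|y\|_{L^2}\leq C[L_\eps y]_{k_0}$ for some $k_0$ and all small $\eps$. Otherwise there are $\eps_n\to0$ and smooth $y_n$ with $\|y_n\|_{L^2}=1$ and $[L_{\eps_n}y_n]_n\to0$. By \eqref{apriori}, $y_n$ is bounded in every $H^k$. A subsequence then converges to a nonzero smooth element of $\ker L_0$, contradicting Lemma \ref{lemkernel}.

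This proves the estimate for $k\geq k_0$. Since $L_\eps$ is injective and has index zero, it is invertible.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

\textbf{Step 1: existence.} Fix a large $k$. Over $S'$, the component $w_2$ of $Q_\eps(y)$ has the form $Q_2(q)+tQ_3(y)$. Since $H^k$ is an algebra, the bilinear form associated with $Q_\eps$ satisfies
\[
[Q_\eps(y,y')]_k\leq C\|y\|_{(k)}\|y'\|_{(k)}
\]
uniformly in $\eps$. Also $[\mathcal F_\eps]_k\leq C\eps^2$.

By Proposition \ref{propinverse} and the contraction principle, there is $\delta_k>0$ such that for small $\eps$ the equation \eqref{system} has exactly one solution $y_\eps$ with $\|y_\eps\|_{(k)}\leq\delta_k$. It satisfies $\|y_\eps\|_{(k)}\leq C\eps^2$, and it is smooth by ellipticity. By uniqueness, the solutions obtained for two values of $k$ agree for small $\eps$. The linearization $L_\eps+2Q_\eps(y_\eps,\cdot)$ is invertible. So $x_\eps(m)=x_0+y_\eps$ has the stated properties.

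\textbf{Step 2: uniqueness.} By gauge covariance, $L_\eps y_u$ consists of $\mathcal P_\eps u$ and of $iu$ times the Dirac component of $\mathcal F_\eps$. Apply Proposition \ref{propinverse} to $y_u$, with $k+1$ in place of $k$. Since $\|u\|_{H^{k+2}}\leq C\|y_u\|_{(k+1)}$, we obtain for small $\eps$
\begin{equation}\label{gaugeinv}
\|u\|_{H^{k+2}}\leq C\|\mathcal P_\eps u\|_{H^{k+2}} .
\end{equation}

Now let $x_n=(A_0-ia_n,\alpha_n,\beta_n)$ represent points of $\mathcal M_{\eps_n}$ and converge to $x_0$ in $C^\infty$. The gauge condition for the transform of $x_n$ by $e^{iu}$ is
\[
d^*(a_n+du)+2\Im(\bar\alpha_0e^{iu}\alpha_n)=0 .
\]
The left side is $\mathcal P_{\eps_n}u$ plus a remainder. In $H^{k+2}$ this remainder is $o(1)$ at $u=0$, and it has small Lipschitz constant on a small ball. By \eqref{gaugeinv} and the contraction principle there is a solution $u_n\to0$ in $H^{k+2}$. The transformed monopole solves \eqref{system} with $\|y\|_{(k)}\to0$. By Step 1 it equals $x_{\eps_n}(m)$ for large $n$.\qed

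\subsection{Proof of Theorem \ref{thmC}}

\textbf{Step 1: transversality.} A variation $\dot\eta$ changes the Cauchy--Riemann operator by $-\Pi(\dot\eta,0)$. Over a point outside $\overline U$ these variations span $\ker T^*$. Indeed, an element of $\ker T^*$ which is orthogonal to all of them has the form $(0,\dot\alpha)$. It then satisfies $\bar\alpha\dot\alpha=0$, so it vanishes.

Consider the linearized operator with any subset of the point constraints imposed. An element of its cokernel solves the adjoint Cauchy--Riemann equation away from the points $\pi(o_i)$. If it is orthogonal to all the variations, then it vanishes on an open set, and hence everywhere by unique continuation.

The Sard--Smale argument of \cite[Chapter 3]{MS} now gives a residual set of $\eta$ with the following property. For every class $\cc'$, the holomorphic sections of class $\cc'$ through any $j$ of the points $o_i$ are transversally cut out. By \eqref{index} they form a manifold of dimension $\cc'^2-K\cdot\cc'-2j$. For such $\eta$, the set $\mathcal M$ is countable and its elements are rigid.

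\textbf{Step 2: absence of bubbling.} Apply Theorem \ref{thmcpt} to a sequence $x_n\in\mathcal M_{\eps_n}$ with $\eps_n\to0$. The fibres are irreducible, so $\cc(m)=\cc-\nu[\Sigma]$, where $\nu\geq0$ counts the fibres in $W$ and over $Z$ with their multiplicities. Since $K\cdot[\Sigma]=2\gen-2$,
\[
\operatorname{ind}D_m=2l-2\nu(d+1-\gen).
\]
The section $m$ passes through every $o_i$ which does not lie over $Z$, and so through at least $\max(l-\nu,0)$ of these points. By Step 1,
\[
l-\nu(d+1-\gen)-\max(l-\nu,0)\geq0 .
\]
Under either hypothesis on $d$ this forces $\nu=0$. Thus $W=0$, $Z=\emptyset$ and $m\in\mathcal M$. By Theorem \ref{thmB}, we have $x_n=x_{\eps_n}(m)$ for large $n$ along the subsequence.

\textbf{Step 3: conclusion.} Distinct sections give inequivalent adiabatic solutions. So for $m\neq m'$ we have $x_\eps(m)\neq x_\eps(m')$ when $\eps$ is small.

Suppose that $\mathcal M=\{m_1,m_2,\dots\}$ is infinite. Choose $\eps_n\to0$ such that $x_{\eps_n}(m_1),\dots,x_{\eps_n}(m_n)$ are defined and distinct. Step 2, applied to the sequence $x_{\eps_n}(m_n)$, gives a contradiction. Hence $\mathcal M$ is finite, and $m\mapsto x_\eps(m)$ is injective for small $\eps$. If it were not surjective for some sequence $\eps_n\to0$, Step 2 would again give a contradiction.\qed

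\appendix

\section{A Degenerate Kazdan--Warner Equation}\label{appA}

In this appendix we prove the two scalar results used above. Let $Y=\pi^{-1}(D)$, with the K\"ahler metric $g_\chi$ and the Laplacian $\Delta=d^*d$. Near $\partial Y$, the operator $\Delta$ is the fibre Laplacian $\Delta_V$ plus $\chi$ times a second order operator with smooth coefficients. We may assume that $D=\{|s|<R\}$ is a single disc.

\begin{lemma}\label{lemmax}
Let $h$ be a bounded solution of $(\Delta+b)h=0$ on $Y$, where $b\geq0$. Suppose that $h$ tends to zero at every point of $\partial Y$ outside finitely many fibres. Then $h=0$.
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_j\in\partial D$ be the exceptional points. The function
\[
\varphi=1+\sum_i\log\frac{2R}{|s-z_i|}
\]
is positive and pluriharmonic on $Y$, and hence harmonic. The maximum principle gives $|h|\leq\vartheta\varphi$ for every $\vartheta>0$.
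\end{proof}

The lemma applies to the difference of two solutions of the next equation, because the nonlinearity is monotone. The nondegenerate form of this equation goes back to \cite{KW}.

\begin{lemma}\label{lemKW}
Let $\alpha$ be a smooth section of a Hermitian line bundle over $\pi^{-1}(U)$ which does not vanish identically on any fibre near $\partial D$. Let $v\in\chi C^\infty$. Then there is a smooth function $h$, vanishing outside $Y$, with
\begin{equation}\label{KW}
\Delta h+|\alpha|^2(e^{2h}-1)=v .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Subtracting an approximate solution from $h$ gives an equation of the same form, with $\alpha$ multiplied by a positive function and $v$ replaced by the error. Suppose that $v\in\zeta^jC^\infty$ with $j\geq4$. As approximate solution take $(\Delta_V+2|\alpha|^2)^{-1}v$, cut off away from $\partial D$. It lies in $\zeta^jC^\infty$, and its error lies in $\zeta^{j+2}C^\infty$. So for any given $M\geq4$ we may assume that $v\in\zeta^MC^\infty$.

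\textbf{Step 2.} The function $\Delta(R^2-|s|^2)$ is a positive multiple of $|ds|^2_\chi$. It is therefore at least $c\chi$ outside any neighbourhood of the critical point. Choose $\varphi_0\geq0$ with compact support in $Y$ and with $\Delta\varphi_0>0$ at the critical point. For suitable large constants, the function
\[
\varphi=C_1\big(\varphi_0+C_2(R^2-|s|^2)\big)
\]
satisfies $\Delta\varphi\geq|v|$. Thus $\varphi$ and $-\varphi$ are a supersolution and a subsolution of \eqref{KW}. The monotone method on an exhaustion of $Y$ gives a solution with $|h|\leq\varphi$. In particular $h\to0$ at $\partial Y$.

\textbf{Step 3.} Near $\partial Y$ we have $(\Delta+b)h=v$, where $b=|\alpha|^2(e^{2h}-1)/h\geq|\alpha|^2$. The function $\varphi_1=(\Delta_V+|\alpha|^2)^{-1}1$ is smooth and positive there, and
\[
(\Delta+b)(\zeta^M\varphi_1)\geq\zeta^M(1-C\zeta^2).
\]
The maximum principle on a thin collar gives $|h|\leq C\zeta^M$. Interior estimates on the unit balls of $g_\chi$ then give $|\nabla^jh|\leq C\zeta^{M-2j}$ for the fixed metric. So the extension of $h$ by zero is of class $C^j$ whenever $2j<M$.

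By Lemma \ref{lemmax}, the resulting solution of the original equation does not depend on $M$. It is therefore smooth.
\end{proof}

\end{document}
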